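\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\title{Angle Graphs and Fully Dynamic Planarity\\ in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains a planar embedding of a graph
of order $n$ under insertions and deletions of edges, and rejects exactly those
insertions that would make the graph non-planar, in $O(\log n)$ amortized time
per operation. This improves the $O(\log^3 n)$ bound of Holm and Rotenberg and
matches the lower bound of P\u{a}tra\c{s}cu and Demaine. The proof rests on
properties of the cycles of length at most four in the angle graph.
\end{abstract}

\section{Introduction}

Hopcroft and Tarjan \cite{HT} settled the complexity of planarity testing for a
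graph that is given once and for all. The Left-Right algorithm of de Fraysseix,
Ossona de Mendez and Rosenstiehl \cite{FOR} reaches the same linear bound with
elementary data structures, thanks to a topological criterion suited to the
problem. When edges are only inserted, La Poutr\'e \cite{LP}, improving on
Di Battista and Tamassia \cite{DT}, obtained inverse-Ackermann amortized time.

The complexity of the \emph{fully dynamic} problem, in which edges are both
inserted and deleted, has remained open. The update time was brought down to
$O(n^{2/3})$ by Galil, Italiano and Sarnak \cite{GIS}, to $O(\sqrt n)$ by
Eppstein, Galil, Italiano and Spencer \cite{EGIS}, and to amortized
$O(\log^3 n)$ by Holm and Rotenberg \cite{HR20}. P\u{a}tra\c{s}cu and Demaine
\cite{PD} proved a lower bound of $\Omega(\log n)$ in the cell-probe model. We
close this gap: \emph{fully dynamic planarity testing and embedding take
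$O(\log n)$ deterministic amortized time per operation}
(Theorem~\ref{thm:main}).

The difficulty is that a new edge may fit only after many changes to the
embedding. The algorithm of \cite{HR20} makes $O(\log n)$ amortized changes,
called flips. It finds each of them in time $O(\log^2 n)$ with a data structure
for embedded graphs \cite{HR17}. Here a flip must be found and performed in
constant amortized time. We keep $O(\log n)$ nested subgraphs of the angle graph,
the last of which has bounded size. Each is derived from the previous one by
three local rules, and an operation costs constant amortized time in each of
them. Small substitutes for a planar graph go back to \cite{GIS,EGIS}, and
periodically rebuilt hierarchies are a standard tool \cite{BS,CGHPS}. Such
hierarchies usually lose at least a constant factor at each level. Our rules are
designed to avoid this loss.

Section~\ref{sec:angle} introduces angle graphs, their flips, and a potential
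function on their subgraphs.

Section~\ref{sec:planar} relates these notions to planarity. We show that an
edge can be added if and only if the angle graph contains a certain chain of
short cycles. We then state the three rules, and prove that the subgraph they
produce still contains such a chain.

The algorithm is given and analysed in Section~\ref{sec:algo}. Its constants
are very large, and we make no claim of practical efficiency.

Throughout, $G$ is a simple planar graph, not necessarily connected, on a fixed
set of $n\geq2$ vertices. Auxiliary graphs may have parallel edges. The model of
computation is the RAM with words of $\Theta(\log n)$ bits.

\section{Angle Graphs}
\label{sec:angle}

We associate with $G$ a family of polygons, called \emph{cells}, whose corners
are alternately black and white. An edge $xy$ gives a quadrangle whose black
corners are named $x$ and $y$. A vertex $x$ gives a digon $t_x$ whose black
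corner is named $x$.

\begin{definition}
A \emph{gluing} is a perfect matching of the sides of the cells in which matched
sides have black ends with the same name. Identifying matched sides, black end
to black end, produces a closed surface. The gluing is an \emph{embedding} if
every component of this surface is a sphere and, for each $x$, the corners named
$x$ form a single point. The \emph{angle graph} $R$ is the bipartite graph drawn
on the surface by the sides. We call its vertices \emph{points} and its edges
\emph{angles}.
\end{definition}

The black diagonals of the quadrangles draw each component of $G$ on a sphere,
and every drawing arises in this way. Black points are the vertices of $G$ and
white points are its faces. No orientation of the spheres is recorded.

\begin{definition}
A \emph{noose} is a cycle of $R$ of length $2$ or $4$. It divides its sphere
into two closed discs, its \emph{halves}.

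To \emph{flip} a $4$-noose is to cut along it and glue the halves back with the
two white points exchanged. To \emph{flip} a $2$-noose with black point $x$ is to
cut along it, close each half into a sphere, slit one angle at $x$ in each of the
two spheres, and glue the slits to each other.
\end{definition}

A flip turns an embedding of $G$ into an embedding of $G$, and it rematches at
most eight sides. The following fact is classical.

\begin{lemma}
\label{lem:whitney}
Any two embeddings of a connected graph are related by a sequence of flips.
\end{lemma}

\begin{proof}
For a $2$-connected graph without digons this is Whitney's theorem (\cite{W};
see \cite[Section~2.6]{MT}). In general, regard digons as blocks, allow some of
them to be absent, and use induction on the number of blocks. Take an end-block,
attached at $x$. In both embeddings, flips of $2$-nooses at $x$ make it a half of
a $2$-noose. The two halves, closed into spheres, can be transformed separately:
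a flip in one extends to the whole, since the other merely sits in an angle.
A last flip at $x$ joins them as required.
\end{proof}

A set $O$ of angles is viewed as a subgraph of $R$, with $p(O)$ points and $c(O)$
components.

\begin{definition}
Let $S(O)$ be the surface obtained by cutting along all the angles of $O$. Its
components are the \emph{tiles} of $O$, and its boundary cycles are the
\emph{holes} of $O$. A point outside $O$ is an \emph{inner} point of $S(O)$.
A point of $O$ has one or more copies in $S(O)$, called \emph{boundary} points.
\end{definition}

Tiles correspond to the faces of $O$ and holes to its facial walks. Distinct
holes of a tile run along distinct components of $O$. By Euler's formula there
are $|O|-p(O)+2c(O)$ holes.

\begin{definition}
Let $s=18^{34}$. Put $\varphi(\ell)=18^\ell$ for $\ell\leq34$ and
$\varphi(\ell)=s(\ell-33)$ for $\ell\geq34$. The \emph{potential} of $O$ is the
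non-negative integer
\[
\Phi(O)=66\,s\,c(O)+\sum_{\text{holes }A}\varphi(|A|).
\]
\end{definition}

The total length of the holes is $2|O|$. Hence, with
$\psi(\ell)=\varphi(\ell)-s(\ell-33)$,
\begin{equation}
\label{eq:local}
\Phi(O)=33\,s\,p(O)-31\,s\,|O|+\sum_{\text{holes }A}\psi(|A|).
\end{equation}
The function $\psi$ vanishes for $\ell\geq34$. So the change of $\Phi$ caused by
adding a few angles can be computed locally in $S(O)$, without knowing which
boundary points lie on the same long hole. Moreover, adding one angle increases
$\Phi$ by at most an absolute constant, which we take to be an integer
$\kappa\geq1$.

A \emph{bridge} is a set $J$ of angles outside $O$ that is connected through inner
points. If $J$ touches exactly one hole $A$, a \emph{retraction} of $J$ is a graph
homomorphism from $A\cup J$, as drawn in $S(O)$, to $A$ that is the identity on
$A$. Retractions of planar graphs onto cycles were studied by Quilliot \cite{Q}
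and by Haney et al.\ \cite{HLM}, from whom we take the idea of looking for a face
enclosed by no short cycle.

\begin{lemma}
\label{lem:retract}
Let $J$ be a bridge with at most $16$ angles that touches some hole. Either $J$
touches a single hole and has a retraction, or $\Phi(O\cup J')<\Phi(O)$ for some
$J'\subseteq J$.
\end{lemma}

\begin{proof}
Suppose that $J$ touches two holes, of lengths $\ell_1$ and $\ell_2$. Let $J'$ be
a path joining them through inner points. Adding $J'$ merges two components of
$O$ and merges the two holes. The potential decreases, because
\[
\varphi(\ell_1)+\varphi(\ell_2)+66s\geq s(\ell_1+\ell_2)>\varphi(\ell_1+\ell_2+32).
\]

Now let $J$ touch a single hole $A$, of length $\ell$. Cap the other holes of the
tile, so that $A\cup J$ is a connected plane bipartite graph with outer cycle $A$.

Assume first that some inner face is enclosed by no cycle shorter than $\ell$.
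By decomposition into cycles, a closed walk that winds $k$ times around this face
has length at least $|k|\ell$. Take the infinite cyclic cover of $A\cup J$ defined
by the winding number, and identify the lift of $A$ with $\mathbb Z$. This line is
geodesic. Indeed, a path from $a$ to $a'>a$ shorter than $a'-a$ could be continued
along the line to some $a+k\ell$, with total length less than $k\ell$. Put
\[
h(z)=\min_{a\in\mathbb Z}\,\bigl(a+\operatorname{dist}(a,z)\bigr).
\]
Then $h$ is finite, fixes $\mathbb Z$, and commutes with the translation by
$\ell$. As the graph is bipartite, $h$ changes by exactly $1$ along each edge.
So $h$ induces a retraction.

Assume next that every inner face is enclosed by a cycle shorter than $\ell$. For
a set $X$ of inner faces, let $b(X)$ be the number of edges separating a face in
$X$ from a face not in $X$. The inner faces are covered by sets with $b<\ell$.
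Since
\[
b(X\setminus Y)+b(Y\setminus X)\leq b(X)+b(Y),
\]
one of any two intersecting sets can be replaced by its difference with the
other. Repeating this gives a partition into classes with $b<\ell$. Take the graph
formed by $A$ and the angles of $J$ that separate different classes, and let $J'$
consist of the angles of $J$ in the component of $A$. Adding $J'$ to $O$ leaves
$c(O)$ unchanged. It replaces $A$ by at most $17$ holes, each shorter than $\ell$,
of total length at most $\ell+32$.

If $\ell\leq34$, these holes contribute at most
$17\cdot18^{\ell-1}<\varphi(\ell)$. If $\ell>34$, those of length less than $34$
contribute less than $s$ in all. The others contribute at most
$s(\ell-34)=\varphi(\ell)-s$, whether there are none, one or several of them.
\end{proof}

\section{Angle Graphs and Planarity}
\label{sec:planar}

In this section $u$ and $v$ are distinct vertices in the same component of $G$,
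and $w_u,w_v$ are the white points of the digons $t_u,t_v$. A closed walk of $R$
is \emph{odd} if it crosses an arc from the interior of $t_u$ to the interior of
$t_v$ an odd number of times. Thus a noose is odd when $t_u$ and $t_v$ lie in
different halves.

\begin{definition}
Let $N\subseteq R$. A \emph{pivot} of $N$ is the black point of an odd $2$-noose
of $N$. A \emph{link} of $N$ between two white points $f$ and $g$ is a subgraph of
$N$ of one of two kinds:
\begin{itemize}
\item an odd $4$-noose through $f$ and $g$;
\item a \emph{pivot link}: an odd $2$-noose with black point $x$, together with an
angle $xf$ and an angle $xg$, which may belong to the noose.
\end{itemize}
A \emph{chain} is a sequence $f_0,\delta_1,f_1,\dots,\delta_m,f_m$ with $m\geq0$,
where $\delta_i$ is a link between $f_{i-1}$ and $f_i$. We then write
$f_0\approx_N f_m$.
\end{definition}

We shall use three immediate remarks.
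\begin{itemize}
\item The white points of an odd closed walk of length $4$ are equal or linked.
\item Parallel angles at a black point that is not a pivot can be substituted for
one another without changing parities.
\item If $x,y$ are the black points of an odd $4$-noose and $xfy$ is a path with
$f$ outside the noose, then this path forms an odd $4$-noose with one of the two
$x$--$y$ paths of the noose.
\end{itemize}

For a link $\delta_i$, let $\gamma_i$ be its noose, and let $U_i$ and $V_i$ be the
halves of $\gamma_i$ containing $t_u$ and $t_v$ respectively.

\begin{lemma}
\label{lem:nested}
If $w_u\approx_N w_v$, then $N$ contains a chain from $w_u$ to $w_v$ such that:
\begin{enumerate}
\item[(a)] no $4$-noose of the chain contains a pivot, and no pivot lies on two
links;
\item[(b)] the links before $\delta_i$ lie in $U_i$ and the links after $\delta_i$
lie in $V_i$; if $\delta_i$ has pivot $x$, then its angles $xf_{i-1}$ and $xf_i$
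lie in $U_i$ and $V_i$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a shortest chain, and use a pivot link whenever one is available. Then (a)
holds. In a pivot link, take the angle $xf$ on the noose whenever $f$ is on the
noose. Between a given non-pivot black point and a given white point, always use
the same angle. By symmetry it suffices to prove the assertions about $V_i$.

By minimality, no $f_k$ with $k>i$ lies on $\gamma_i$. Suppose that $\gamma_i$
separates $f_{k-1}$ from $f_k$, where $k\geq i+2$. Then the black points of
$\delta_k$ lie on $\gamma_i$. By (a), both links are $4$-nooses. By the third
remark, $f_{i-1}$ is linked to $f_{k-1}$ or to $f_k$, contradicting minimality.
Since $w_v\in V_i$, all the points $f_k$ with $k>i$ are interior to $V_i$.

Let $k>i$. If $\delta_k$ is a pivot link, its pivot is adjacent to $f_k$ and is not
on $\gamma_i$, so $\delta_k\subseteq V_i$. If $\delta_k$ is a $4$-noose, each of
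its angles either has an end interior to $V_i$ or joins $f_i$ to a black point of
$\gamma_i$. In the latter case it is an angle of $\gamma_i$, by our choices.
Finally $f_i\in V_i$, since $f_i$ lies on $\delta_{i+1}$ or equals $w_v$. This
gives the last assertion.
\end{proof}

We call such a chain \emph{nested}. To \emph{straighten} its link $\delta_i$ is to
flip $\gamma_i$; for a pivot link, the angles to be slit are $xf_{i-1}$ and $xf_i$.
This rematches only sides of angles of $\delta_i$, and it merges the point
$f_{i-1}$ of $U_i$ with the point $f_i$ of $V_i$. The earlier links are carried by
$U_i$ and the later ones by $V_i$. They again form a chain satisfying (b), in
which the pivot of a pivot link lies on no other link. Hence any set of links can
be straightened one after another. Straightening all of them makes $w_u=w_v$.

The next criterion recasts known conditions for inserting an edge, usually
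expressed with SPQR-trees \cite{DT,GMW,HR20}. In this form it makes sense in any
subgraph of $R$.

\begin{theorem}
\label{thm:criterion}
The graph $G+uv$ is planar if and only if $w_u\approx_R w_v$.
\end{theorem}

\begin{proof}
Straightening a nested chain brings $u$ and $v$ onto a common face, so the
condition is sufficient.

For necessity, observe that the pivots of $R$ are $u$, $v$ and the vertices that
separate $u$ from $v$ in $G$. Indeed, a $2$-noose meets $G$ in its black point
only. Conversely, for each such vertex $x$ some set of cells contains exactly one
of $t_u,t_v$ and is bounded by angles at $x$. Its boundary decomposes into
$2$-nooses, one of which is odd. So the pivots do not depend on the embedding, and
a chain exists whenever $u$ and $v$ share a face. By Lemma~\ref{lem:whitney}, it
remains to show that the relation $w_u\approx_R w_v$ survives the flip of any
noose $\gamma$.

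We use only chains whose $4$-nooses avoid pivots. Let $D$ be a half of $\gamma$
containing $t_u$ or $t_v$. Say that a chain is \emph{inside} $D$ if its $4$-nooses
and the angles $xf,xg$ of its pivot links lie in $D$. Such a chain survives the
flip. This is clear for pivot links. A $4$-noose keeps its parity, because the
other half of $\gamma$ stays on the same side of it unless $\gamma$ is a $2$-noose
through one of its black points. In that case the point is not a pivot, so the
other half contains neither $t_u$ nor $t_v$.

Suppose that $\gamma$ is even, with $t_u,t_v\subseteq D$. Send each point outside
$D$ to a point of $\gamma$ of the same colour. As $\gamma$ is complete bipartite,
this extends to a homomorphism that fixes the angles of $D$. It preserves
parities, and so yields a chain from $w_u$ to $w_v$ inside $D$.

Suppose that $\gamma$ is odd, with $t_u\subseteq D$. We find a chain inside $D$
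from $w_u$ to $\gamma$. We may assume $w_u\notin\gamma$. Follow the given chain up
to its first point $g$ that is not interior to $D$. Only the last link $\delta$,
from $f$ to $g$, may fail to be inside $D$, and its black points lie in $D$.
\begin{itemize}
\item If $\delta$ has a pivot interior to $D$, there is nothing to do.
\item If $\delta$ has a pivot on $\gamma$, replace $g$ by a white point of
$\gamma$, reached by an angle of $\gamma$.
\item If $\delta$ is a $4$-noose and $g\in\gamma$, replace its angles outside $D$
by parallel angles of $\gamma$.
\item If $\delta$ is a $4$-noose and $g\notin\gamma$, both its black points lie on
$\gamma$. The third remark links $f$ to a point of $\gamma$ inside $D$.
\end{itemize}
Similarly there is a chain from $w_v$ to $\gamma$ inside the other half. After the
flip, the ends of these two chains lie on one odd $4$-noose or are adjacent to one
pivot.
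\end{proof}

We now pass from a subgraph $N$ to a smaller subgraph $O\subseteq N$. Put
\[
B=640\kappa,\qquad \Delta=12\kappa B.
\]
The following notions and rules do not depend on $u$ and $v$.

\begin{definition}
The angles of $N\setminus O$ are \emph{free}. The \emph{degree} of a point of
$S(O)$ is the number of free angles at it. A \emph{patch} is a set of free angles
that is connected in $S(O)$.

A noose of free angles is \emph{loose} if it is disjoint from $O$ or meets $O$ in
a single black point. A half of a loose noose is \emph{heavy} if the noose and $B$
other angles of this half form a patch. Otherwise it is \emph{light}.

A \emph{rearrangement} of a patch is a rematching of its sides that yields an
embedding, leaves the holes of $O$ unchanged as cyclic sequences of sides, and
changes the degrees of the boundary points by at most $6B$ in total absolute value.
\end{definition}

\begin{description}
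\item[Rule 1.] If a point has degree greater than $2\Delta$, take $2\Delta+1$
consecutive free angles at it and add the middle one to $O$.
\item[Rule 2.] If both halves of a loose noose are heavy, add the noose to $O$.
\item[Rule 3.] Let $P$ be a patch with at most $3B$ angles. If, after some
rearrangement of $P$ (possibly trivial), adding at most $16$ of its angles to $O$
decreases $\Phi$, perform the rearrangement and add these angles.
\end{description}
Rules 2 and 3 are applied only when all the points of the patches concerned have
degree at most $2\Delta$. The pair $(N,O)$ is \emph{stable} if no rule applies.

\begin{theorem}
\label{thm:lift}
Let $(N,O)$ be stable, and let $O$ contain the angles bounding $t_u$ and $t_v$.
If $w_u\approx_N w_v$, then $w_u\approx_O w_v$.
\end{theorem}

\begin{proof}
All degrees are at most $2\Delta$. Take a nested chain in $N$. A \emph{run} is a
sequence $\delta_a,\dots,\delta_b$ of consecutive links that have loose nooses,
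have no white point in $O$, and together form a patch. As $w_u$ and $w_v$ lie in
$O$, a run has two \emph{neighbours} $\delta_{a-1}$ and $\delta_{b+1}$.

\medskip\noindent\emph{Step 1: runs are small.}
By Rule 2, each noose of a run has a light half. Hence there is an index $i$, with
$a-1\leq i\leq b$, such that $U_i$ is light (if $i\geq a$) and $V_{i+1}$ is light
(if $i<b$). The angles of the run in one of these halves form a patch containing
its noose, so there are at most $B+3$ of them. By Lemma~\ref{lem:nested}(b), at
most two angles of the run lie in neither half. So the run has at most $2B+8$
angles.

Call a connected subgraph $H\subseteq N$ that meets $O$ \emph{retractable} if each
of its maximal bridges touches a single hole and has a retraction. Such an $H$
meets only one component of $O$. By Lemma~\ref{lem:retract} and Rule 3, one link,
or the union of two consecutive links, is retractable as soon as it meets $O$.
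More generally:

\begin{quote}
$(*)$ Suppose that straightening all but at most two links of a run is a
rearrangement. Then, in the resulting embedding, the union $H$ of the remaining
links of the run and its two neighbours is retractable.
\end{quote}

Indeed, among the free angles of the run and its neighbours, let $P$ be the maximal
patch containing the run. Then $|P|\leq2B+16\leq3B$, and $H$ has at most $16$
angles. Each bridge of $H$ either lies in the rearranged $P$, or shares no point of
$S(O)$ with it and is unaffected by the rearrangement. If a bridge failed the
condition, Lemma~\ref{lem:retract} would make Rule 3 applicable.

\medskip\noindent\emph{Step 2: $w_u$ and $w_v$ lie in the same component of $O$.}
A maximal sequence of consecutive links disjoint from $O$ is a run. Straightening
all its links affects inner points only, so it is a rearrangement. By $(*)$, its
two neighbours meet the same component of $O$. The same holds for consecutive
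links that meet $O$, and the claim follows.

Consequently the interior of a tile other than $t_u,t_v$ is disjoint from a
connected set containing $t_u$ and $t_v$. So \emph{every closed walk in such a tile
is even}. In particular, the noose of every link meets $O$.

\medskip\noindent\emph{Step 3: projections.}
If $H$ is retractable, retractions of its maximal bridges combine into a
homomorphism $H\to O$ that fixes $H\cap O$. We call it a \emph{projection}. It
preserves the parity of closed walks, since a walk between boundary points and its
retracted image form a closed walk in a tile. Hence all the white points of the
image of a link $\delta$ lie in one class of $\approx_O$. We examine whether this
class depends on the projection.
\begin{itemize}
\item If a white point of $\delta$ lies in $O$, it is fixed and determines the
class.
\item Otherwise, if $\delta$ is a pivot link, its pivot $x$ lies in $O$ and is a
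pivot of $O$. The class is that of the neighbours of $x$ in $O$.
\item Otherwise, if $\delta$ is a $4$-noose with both black points in $O$, its two
white points lie in different bridges and are projected independently. Changing
one image at a time does not change the class.
\item There remains a $4$-noose that meets $O$ in a single black point $x$. In
$S(O)$ it is a path of length $4$ between two distinct copies $p,q$ of $x$ on one
hole $A$. Their distance on $A$ is not $2$, for otherwise $x$ would be a pivot. So
the image is a path of length $4$ from $p$ to $q$ on $A$. This path is unique
unless $|A|=8$.
\end{itemize}
Call $\delta$ \emph{exceptional} if it is of the last type with $|A|=8$. Every
other link has a well-defined class. The class of the first link contains $w_u$,
and that of the last contains $w_v$. Two consecutive non-exceptional links have the
same class, as their union has a projection. It remains to pass over a maximal
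sequence of exceptional links. Such a sequence is a run.

\medskip\noindent\emph{Step 4: runs of exceptional links.}
Consecutive links of the run share an inner point, so they touch the same hole $A$.
They also join the same opposite black points $p,q$ of $A$. Otherwise the two
remaining black points of $A$ would be copies of one vertex. That vertex would lie
in both halves of a noose joining $p$ to $q$, and so would be $x$. A path from $p$
to $q$ on $A$, which is an odd closed walk of $R$, would then split into two closed
walks of length $2$ at $x$, making $x$ a pivot.

Straightening one link of the run exchanges the parts of $p$ and $q$ that lie
beyond its noose. Straightening a second one exchanges them back beyond the second
noose. The combined effect is to reflect the region between the two nooses, and the
holes are unchanged.

Take $i$ as in Step 1. Straighten the largest possible even number of links among
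$\delta_a,\dots,\delta_i$, and likewise among $\delta_{i+1},\dots,\delta_b$. At
most two links remain. The reflected regions lie in the light halves $U_i$ and
$V_{i+1}$, each of which contains at most $B+1$ free angles at $p$ or $q$. So the
degrees of $p$ and $q$ change by at most $2B+2$ each, and no other boundary degree
changes. We have performed a rearrangement.

By $(*)$, the remaining links and the two neighbours have a common projection.
The rearrangement does not alter the relation $\approx_O$, the neighbours, or their
attachments to the holes. Therefore the two neighbours have the same class.
\end{proof}

\section{The Dynamic Planarity Testing Algorithm}
\label{sec:algo}

\subsection{Outline}

Let $L=\lceil\log_2n\rceil$. We maintain an embedding of $G$ and subgraphs
\[
R=R_0\supseteq R_1\supseteq\dots\supseteq R_L .
\]
For $0\leq j<L$, \emph{level} $j$ is the pair $(N,O)=(R_j,R_{j+1})$. All levels are
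kept stable by applying the rules. An angle added to $O$ at level $j$ arrives as a
free angle at level $j+1$.

To \emph{build} level $j$ is to start from $R_{j+1}=\emptyset$ and apply the rules
until it is stable. Initially we compute an embedding in linear time, for instance
with \cite{FOR}, and build all levels in increasing order. Level $j$ is rebuilt
whenever the number of operations performed is a multiple of $2^{L-j}$. The levels
above it are then discarded and rebuilt after it. The interval between two
rebuildings of level $j$ is a \emph{period} of that level.

To \emph{expose} a cell is to add the angles that bound it successively to
$R_1,\dots,R_L$, restoring stability after each addition. We shall see that $R_L$
has bounded size. We also use a connectivity structure for $G$, given in
Section~\ref{sec:conn}. The operations are as follows.

\begin{itemize}
\item \emph{Test} whether $G+uv$ is planar. Expose $t_u$ and $t_v$. If $u$ and $v$
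are in different components of $G$, answer yes. Otherwise answer yes if and only if
$w_u\approx_{R_L}w_v$.
\item \emph{Insert} $uv$. Run the test, and reject the edge if it fails. If $u$ and
$v$ are in the same component, straighten a nested chain of $R_L$, slit a path
$u\,w_u\,v$ of $R_L$, and glue a new quadrangle into the slit. Otherwise slit an
angle of $R_L$ at $u$ and another at $v$, and glue the two sides of the quadrangle
at $u$ to the first slit and its two sides at $v$ to the second. The new angles
belong to every $R_j$.
\item \emph{Delete} $uv$. Expose its quadrangle and remove it. Match the two sides
left unmatched at $u$, and likewise at $v$.
\end{itemize}

The test is correct by Theorem~\ref{thm:criterion} and $L$ applications of
Theorem~\ref{thm:lift}. It reads only $R_L$ and its holes. Indeed, a chain lies in
one component of $R_L$, and parities can be computed on the sphere obtained by
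capping the holes of that component.

\subsection{Data Structure and Complexity}

Each side stores the name of its black end and a pointer to its mate. For each
$R_j$ containing it, it has a record that points to its two neighbours on its hole
of $R_j$, and to its records for $R_{j-1}$ and $R_{j+1}$ when they exist. At level
$j$ we can thus walk along a hole of $O$. We can also turn around a point of $S(O)$,
by alternately following a hole pointer of $N$ and the mate pointer of a free angle.
Adding an angle to $O$ requires turning around its two ends, up to the nearest sides
of $O$.

\begin{lemma}
\label{lem:local}
Whether a rule applies at a given free angle is determined by the records within a
bounded distance of it, without following the mate pointers of $O$.
\end{lemma}

\begin{proof}
This is clear for Rule 1. The other rules concern patches of bounded size whose
points have bounded degree. A loose noose is recognized by turning around its points
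and, if it meets $O$, by comparing two names. The order of the angles at its points
tells how the rest of a patch is shared between its halves.

Consider a rematching of a patch that respects names and holes. It yields an
embedding if and only if it preserves the numbers of black and of white inner points.
Indeed, the first condition says that no vertex of $G$ is split, and the second then
says that the Euler characteristic is unchanged. Both are checked on the points of
the patch. Finally, the change of $\Phi$ is given by (\ref{eq:local}).
\end{proof}

So rematching angles of $R_{j+1}$ does not disturb the levels up to $j$.
A rearrangement at level $j$ preserves the holes of $R_{j+1}$, so it does not disturb
the levels above $j$. The next lemma shows that a level passes on only a fraction of
what it receives, plus a constant per operation.

\begin{lemma}
\label{lem:count}
Consider level $j$ during a period, or an initial part of one, with $t$ operations.
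Let $a$ be the initial size of $N$ plus the number of angles it receives. Then the
rules are applied $O(a+t)$ times, and $O$ receives at most $a/4+O(t)$ angles.
\end{lemma}

\begin{proof}
Let $r_k$ be the number of applications of Rule $k$. Rematchings within $O$ change
neither $S(O)$ nor, by (\ref{eq:local}), $\Phi$: the total number of points is fixed
by Euler's formula, and the inner points are unaffected. Inserting or deleting an
edge adds or removes a tile with four sides and no free angle, and changes $\Phi$ by
$O(1)$.

First consider
\[
\sum_{z\text{ inner}}\deg z+\sum_{z\text{ boundary}}\max(0,\deg z-\Delta).
\]
Each angle counted by $a$ contributes at most $2$ to it. Adding an angle to $O$ never
increases it, and Rule 1 decreases it by at least $\Delta$. It equals
$2|N\setminus O|-\sum_{z\text{ boundary}}\min(\deg z,\Delta)$, so a rearrangement
increases it by at most $6B$. Hence
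\[
\Delta r_1\leq2a+6Br_3 .
\]

Next consider $\sum_X\max(0,\sigma(X)-2B)$, where $X$ ranges over the tiles and
$\sigma(X)$ counts the sides of cells of $X$ that belong to angles of $N$. Each angle
counted by $a$ contributes at most $2$. A rearrangement reglues a single tile and, by
Euler's formula, preserves the number of tiles, so it does not change this sum.
Splitting a tile never increases it. Rule 2 separates two parts of a tile with
$\sigma\geq2B$ each, and so decreases it by at least $2B$. Hence
\[
Br_2\leq a .
\]

Finally, $\Phi$ starts at $0$ and is never negative. Rule 3 decreases it, and each
operation exposes at most four angles. Hence
\[
r_3\leq\kappa(r_1+4r_2)+O(t).
\]

As $\Delta=12\kappa B$, these inequalities give $r_3\leq9\kappa a/B+O(t)$ and
$r_1\leq a/B+r_3$. The number of angles received by $O$ is at most
\[
r_1+4r_2+16r_3+O(t)\leq160\kappa a/B+O(t)=a/4+O(t).\qedhere
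\]
\end{proof}

Each level has work lists of free angles, one for Rule 1 and one for the other rules.
When a record changes, the angles within the distance of Lemma~\ref{lem:local} are
put on these lists. We always serve the highest existing level that has work to do,
and give priority to Rule 1. A stable level then receives at most $16$ angles at a
time, and a rearrangement combines boundedly many points of degree at most $2\Delta$.
So all degrees stay bounded, and each examination or application of a rule takes
constant time.

Large degrees can occur at the start of a building. There we exhaust Rule 1 by one
sweep around each point, and compute the holes of $O$ by a second sweep. We then put
all free angles on the lists. Altogether a period costs $O(a+t)$ time.

Let $a_0$ be the largest value of $a$ at level $0$, so that $a_0=O(2^L)$. For
$j\geq0$, let $a_{j+1}$ be the largest number of angles received by $R_{j+1}$ in a
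period of level $j$. Each period of level $j+1$ lies within a period of level $j$, so
Lemma~\ref{lem:count} gives, for an absolute constant $C$,
\begin{equation}
\label{eq:rec}
a_{j+1}\leq a_j/4+C\,2^{L-j}.
\end{equation}
By induction $a_j\leq C'2^{L-j}$, where $C'=\max(4C,a_0/2^L)$. It follows that $R_L$
has bounded size and that there are $O(n)$ records. Moreover, a period of level $j$
costs $O(2^{L-j})$ and lasts $2^{L-j}$ operations. Each level therefore costs constant
amortized time per operation.

\subsection{Connectivity}
\label{sec:conn}

Since the embedding changes $O(\log n)$ times per operation, we need a connectivity
structure that does not refer to it. We partition a spanning forest into clusters, as
Frederickson does \cite{Fr}, and use the same periods as above.

\begin{lemma}
\label{lem:conn}
For each fixed $\varepsilon>0$, any sequence of $t$ edge insertions, edge deletions
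and connectivity queries on a graph that stays planar can be processed
deterministically in time $O(n+t\log n)$ and space $O(n^{1+\varepsilon})$.
\end{lemma}

\begin{proof}
We keep a spanning forest $F$ in dynamic trees \cite{ST}, which support linking,
cutting and connectivity queries in $O(\log n)$ time. The problem is to find a
replacement for a deleted edge of $F$.

We maintain planar graphs $K_0=G,K_1,\dots,K_L$. The graph $K_j$ consists of a forest
$F_j$ and a set $E_j$ of edges of $G-F$ with ends in $F_j$. Here $F_0=F$, and $F_j$ is
a subforest of $F$ in which some vertices of degree $2$ are suppressed.

Some vertices of $F_j$ are \emph{centres}. The components left by their removal are
\emph{pieces}. The \emph{weight} of a piece is the sum of its degrees in $K_j$, and it
is kept at most $2\beta$ for a large constant $\beta$. Each piece adjacent to a centre
is assigned to one such centre. A centre and its pieces form a \emph{cluster}. The
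edges of $E_j$ between two given distinct clusters form a \emph{bundle}, and $E_{j+1}$
consists of one representative of each non-empty bundle. The \emph{terminals} are the
centres and the ends of all representatives chosen during the period. The forest
$F_{j+1}$ is the smallest one that connects the terminals in each tree of $F_j$, with
its non-terminal vertices of degree $2$ suppressed.

The level is built in linear time. Centres are chosen bottom-up, whenever the
accumulated weight exceeds $\beta$. Afterwards it receives \emph{events} from below: a
forest edge is subdivided, a leaf or an isolated vertex appears, or $E_j$ gains an
edge. An event adds at most $2$ to the total weight, and moves no vertex to another
cluster. When the weight of a piece exceeds $2\beta$, its weighted centroid becomes a
centre. This decreases the sum over the pieces of $\max(0,\text{weight}-\beta)$ by at
least $\beta$.

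When a vertex becomes a centre, the resulting pieces are assigned to it, except for
the one adjacent to the former centre, if any. Clusters are thus only refined. Only
$O(\beta)$ edges change bundle, and the old representatives remain in distinct
bundles. Each bundle without a representative receives one. A new terminal is joined
to $F_{j+1}$ by a search within its piece, causing at most two events at the next
level. All this takes constant time if a bundle can be found from its two centres in
constant time. For this we use a trie of constant depth whose nodes are lazily
initialized arrays of length $O(n^\varepsilon)$.

Before inserting or deleting $uv$, we make $u$ and $v$ centres at every level. A forest
edge $uv$ then joins two centres in every $F_j$, so it can be added or removed without
affecting any cluster. Inserting a non-forest edge is an event at level $0$. Deleting
one requires replacing at most one representative at each level.

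Suppose that the forest edge $uv$ is deleted. No cluster meets both resulting trees of
$F$. So if an edge of $E_j$ joins these trees, so does the representative of its bundle.
Hence $E_L$ contains a replacement if there is one. We test the edges of $E_L$ in the
dynamic trees. A replacement is deleted as a non-forest edge and inserted as a forest
edge.

Consider a period with $t$ operations, and let $a$ be the initial size of $K_j$ plus the
number of events. There are $O(a/\beta+t)$ centres. Contracting the clusters preserves
planarity, so the number of bundles is at most three times the number of centres.
A representative disappears only when its edge is deleted, so $O(a/\beta+t)$
representatives are ever chosen. For large $\beta$, the size of $K_{j+1}$ plus its number
of events is thus at most $a/4+O(t)$. This is again recurrence (\ref{eq:rec}). Hence
$|E_L|=O(1)$, and each level costs constant amortized time per operation.
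\end{proof}

\begin{theorem}
\label{thm:main}
There is a deterministic algorithm that, given a planar graph of order $n$, processes
on-line any sequence of $t$ edge insertions, edge deletions and queries ``is $G+uv$
planar?'' in total time $O(n+t\log n)$. It rejects exactly the insertions that would
destroy planarity. It maintains an embedding in which the two neighbours of an edge
around either of its ends are found in constant time.

If no insertion is to be rejected, the planarity of the current graph can be reported
after every update within the same time bound. By \cite{PD}, the amortized time
$O(\log n)$ is optimal.
\end{theorem}

\begin{proof}
The first part follows from the analysis above and Lemma~\ref{lem:conn}. The neighbours
of an edge are read from the mate pointers, skipping at most one digon.

For the second part we use the reduction of \cite{EGIS}. We store a planar subgraph, and
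keep the other edges in a list, to which new edges are appended. After each update we
try to insert edges from the list until one is rejected. The graph is planar if and only
if the list becomes empty. There is at most one rejection per update, and each success is
charged to the insertion of its edge.
\end{proof}

Apart from this list, the space used is $O(n^{1+\varepsilon})$ for any fixed
$\varepsilon>0$. Only the tries of Lemma~\ref{lem:conn} take more than linear space.
Replacing them by hash tables gives space $O(n)$, with the same time bound in
expectation.

\subsection{Example}

Take $K_{2,k}$ with poles $x,y$ and middle vertices $z_1,\dots,z_k$ in circular order, and
let $f_i$ be the face between $z_i$ and $z_{i+1}$. Let $u=z_1$ and $v=z_i$, with their
digons in $f_1$ and $f_i$. The noose $xf_1yf_i$ is odd, and it is a chain by itself.
Straightening it reverses the order of $z_2,\dots,z_i$ and brings $v$ next to $u$. This
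changes eight mate pointers, however large $i$ is.

Now take a path $y_1\dots y_k$, and join each $y_i$ to a further vertex $x$ by two paths
of length $2$, one on each side. For $u=y_1$ and $v=y_k$ the graph $G+uv$ is planar. But
two linked faces are incident with a common $y_i$, so every chain has length $\Omega(k)$.
No subgraph of bounded size of this angle graph contains a chain. This is why Rule 3 must
change the embedding before any edge is requested.

\end{document}
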